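\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSO}{\mathrm{GSO}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fh}{\mathfrak h}
\newcommand{\Fk}{\mathfrak k}
\newcommand{\Fb}{\mathfrak b}
\newcommand{\Fc}{\mathfrak c}
\newcommand{\Fr}{\mathfrak r}
\newcommand{\Fu}{\mathfrak u}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CM}{\mathcal M}
\newcommand{\CU}{\mathcal U}
\newcommand{\CY}{\mathcal Y}
\newcommand{\tG}{\widetilde G}
\newcommand{\tH}{\widetilde H}
\newcommand{\tg}{\widetilde{\mathfrak g}}
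\newcommand{\bp}{\mathbf p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\back}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Epsilon dichotomy for Ginzburg--Rallis type models]{The Epsilon Dichotomy for Models of Ginzburg--Rallis Type: the tempered case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Ginzburg--Rallis model and its analogues, Wan and Zhang conjectured that symplectic root numbers determine the distinguished member of a tempered Vogan packet. Assuming the local Langlands correspondence, in terms of which the conjecture is stated, we prove it for $\GL_6$, $\GSO_8\times\GL_2$ and $\GSO_{12}$, for all tempered packets over every $p$-adic field. Under two further standard conjectures we obtain its weak form for $E_7$. The proof rests on two theorems that do not involve $L$-packets: a positivity property of an intertwining operator on a larger group, and a comparison of Plancherel masses in bounded depth.
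\end{abstract}

\maketitle

\section{Introduction and Main Result}

\subsection{Main results}
Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ arbitrary. The Ginzburg--Rallis model \cite{GR00} consists of $G=\PGL_6$ and a subgroup $H=\PGL_2\ltimes U$. Here $U$ is the unipotent radical of a parabolic subgroup of type $A_1^3$, and it carries a generic character $\psi_H$ fixed by $\PGL_2$. Wan and Zhang \cite{WZ1} found the same configuration in other groups, and attached to each a symplectic representation $\rho_X$ of the dual group. We study the following split groups, which are Models 4, 8, 9 and 10 of \cite{WZ1}. The last four columns are explained in Section 2.2.
$$
\begin{array}{c|c|c|c|c|c}
G&\rho_X&\tG&\Fk&(a_1,a_2)&2d\\ \hline
\PGL_6&\wedge^3&E_6&\mathfrak{sl}_3&(1,2)&20\\
(\GSO_8\times\GL_2)/\GL_1&\mathrm{HSpin}_8\otimes\mathrm{std}&D_6&\mathfrak{gl}_1\oplus\mathfrak{sp}_4&(0,2)&16\\
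\mathrm{PGSO}_{12}&\mathrm{HSpin}_{12}&E_7&\mathfrak{sp}_6&(2,4)&32\\
E_7^{\mathrm{ad}}&\omega_7&E_8&\mathfrak f_4&(4,8)&56
\end{array}
$$
Put $m(\pi)=\dim\mathrm{Hom}_H(\pi,\psi_H)$, and call $\pi$ distinguished if $m(\pi)\ne0$. The quaternion division algebra $D$ gives an inner form $(G_D,H_D)$. For a tempered parameter $\phi$, exactly one member of $\Pi_\phi(G)\cup\Pi_\phi(G_D)$ is distinguished. This is the main theorem of \cite{Wan16} for $\PGL_6$. For the next two groups it is proved in \cite{WZ1}, granting the local Langlands correspondence. The remaining problem is to identify that member.

\begin{conj}[{\cite[Conjectures 1.6 and 1.4]{WZ2}}]\label{conj}
Let $\phi$ be a tempered parameter of $G$.
\begin{enumerate}
\item The distinguished member lies in $\Pi_\phi(G)$ if and only if $\epsilon(\frac12,\rho_X\circ\phi)=1$.
\item It corresponds to the character $\omega_{\phi,H}$ of the component group, whose value at $s$ is the root number of the $(-1)$-eigenspace of a suitable lift of $s$ in $\rho_X\circ\phi$.
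\end{enumerate}
\end{conj}

For $\PGL_6$, part (1) is proved in \cite{Wan16} unless the representation is discrete or is induced from a discrete series of $\GL_4\times\GL_2$. In \cite{WZ2}, parabolic induction and endoscopy reduce the conjecture to smaller models, except when $\Pi_\phi(G)$ is discrete and has one element. Those methods give no information about such packets; see the discussion in \cite{WZ3}. The recent papers \cite{JLX,Ge26} bound the individual multiplicities by one, and \cite{DS26} proves the stability of exterior cube $\gamma$-factors.

For a generic tempered $\pi$, let $\epsilon(\pi)=\pm1$ be the Langlands--Shahidi root number attached to $\rho_X$. Since Conjecture \ref{conj} is phrased in terms of parameters, we have to assume the following.
\begin{enumerate}
\item[(L1)] The local Langlands conjecture holds for $G$ and $G_D$, in the form used in \cite{WZ2}. The properties that we use directly are listed in Section 8.
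\item[(L2)] If $\pi$ is the generic member of $\Pi_\phi(G)$, then $\epsilon(\pi)=\epsilon(\frac12,\rho_X\circ\phi)$.
\end{enumerate}

\begin{thm}\label{main}
Assume (L1) and (L2) for the first three groups of the table. Then both parts of Conjecture \ref{conj} hold for these groups and all tempered parameters.
\end{thm}

There is no condition on $p$ or on the ramification, and discrete series that are not supercuspidal are included. For $E_7$ we need two more hypotheses. The first is the multiplicity formula (Section 2.3), which is known for the other three groups. To state the second, note that $G$ is a quotient of a Levi subgroup of the larger group $\tG$. The standard intertwining operator at $s=\frac12$ defines a nonzero Hermitian form $\CB_\pi$ on the representation of $\tG$ induced from $\pi$ (Section 2.4). Below, ``almost every'' refers to the Plancherel measure $\mu$.
\begin{enumerate}
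\item[(L3)] For almost every tempered packet, with generic member $\pi_0$, the form $\epsilon(\pi_0)\CB_\pi$ is positive semi-definite for each member $\pi$.
\end{enumerate}
This is predicted by the normalization of intertwining operators conjectured by Langlands and Arthur \cite[\S7]{Ar89}.

\begin{thm}\label{main E7}
Let $G=E_7^{\mathrm{ad}}$. Assume (L1), (L2), (L3), and the multiplicity formula for $G$ and $G_D$. Then part (1) of Conjecture \ref{conj} holds for all tempered parameters.
\end{thm}

Both theorems follow from the next two, which use none of (L1)--(L3).

\begin{thm}\label{positivity}
Let $G$ be any group in the table, and let $\pi$ be irreducible and tempered.
\begin{enumerate}
\item If $m(\pi)\neq0$, then $\CB_\pi\geq0$.
\item For almost every generic $\pi$ we have $\epsilon(\pi)\CB_\pi\geq0$.
\end{enumerate}
In particular, if $G$ is adjoint, every distinguished generic discrete series has root number $1$.
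\end{thm}

\begin{thm}\label{mass}
Let $G$ be one of the first three groups, or let $G=E_7^{\mathrm{ad}}$ and assume the multiplicity formula. For all large even integers $r$,
$$\int_{\mathrm{depth}(\pi)\le r}m(\pi)\,d\mu(\pi)\ \geq\ \mu\{\pi\text{ generic}:\ \mathrm{depth}(\pi)\le r,\ \epsilon(\pi)=1\}.$$
\end{thm}

\begin{rmk}
For $\PGL_6$ hypothesis (L1) is a theorem, and our argument gives $m(\pi)=\frac12(1+\epsilon(\pi))$ for all tempered $\pi$ with no assumption. We do not treat non-tempered packets, the unitary models, or the model $\mathrm{GSp}_6\times\mathrm{GSp}_4$ of \cite{WZ1}.
\end{rmk}

\subsection{Organization of the paper and remarks on the proofs}
Theorem \ref{positivity} leads to an inclusion between two sets of packets, and Theorem \ref{mass} shows that the inclusion is an equality. A discrete series is an atom of $\mu$, so an asymptotic form of Theorem \ref{mass} would not suffice. The main point is that both sides of the inequality are \emph{exactly} homogeneous in $q^r$. Their leading terms, which the orbit method computes, therefore control the representations of every depth.

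Section 2 fixes notation and recalls known results. In Section 3 we prove Theorem \ref{positivity} by writing the intertwining operator as $T^*T$. The subgroup $G_2\ltimes\widetilde U$ used there is the one with which Pollack, Wan and Zydor \cite{PWZ19} studied the global Ginzburg--Rallis period, and our computation is a local $L^2$ counterpart of theirs. Section 4 proves the Lie algebra version of the dichotomy.

Section 5 constructs test vectors. It adapts ideas of Howe \cite{How77}, Rodier \cite{Rod75}, M\oe glin--Waldspurger \cite{MW87} and Nelson--Venkatesh \cite{NV21}. Sections 6 and 7 compute the two sides of Theorem \ref{mass}. Writing a local coefficient as an integral over a unipotent radical, as in Section 6, goes back to Shahidi \cite{Sha02}. Section 8 finishes the proofs of Theorems \ref{main} and \ref{main E7}.

\section{Preliminaries}

\subsection{Notation and conventions}
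Let $\varpi$ be a uniformizer, $q$ the order of the residue field, and $\psi$ a nontrivial character of $F$. We write $G$ also for $G(F)$, and identify $\Fg$ with its dual by an invariant form $\la\,,\ra$. We give $\Fg$ the self-dual measure, and $G$ the measure for which $\exp$ preserves volume near $0$. For a lattice $\Lambda$, the dual lattice with respect to $\psi$ is $\Lambda^\perp$.

Let $B=TN_0$ be a Borel subgroup of $G$ and $\bp:\Fg\to\Fc=\Fg/\!/G$ the Chevalley map. At a regular element $\xi$, the Liouville measure on the orbit is the self-dual measure on $\Fg/\Fg_\xi$ for $\psi(\la\xi,[\cdot,\cdot]\ra)$. On the regular set, $d\xi$ is the product of the Liouville measures and a measure $dy$ on $\Fc$, which is given by an algebraic form. Scaling by $\varpi^{-1}$ multiplies $dy$ by $q^{\dim B}$.

A \emph{family} consists of the representations $I(\sigma_\lambda)$ induced from the unitary unramified twists of a discrete series $\sigma$ of a Levi subgroup. The sign $\doteq$ means equality up to a factor $c_1c_2^s$, with $c_1,c_2>0$ independent of $\pi$.

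\subsection{The models}
Let $\tG$ be split adjoint of type $E_6$, $E_7$ or $E_8$. For the second row of the table, $G$ is a Levi subgroup of $\mathrm{PGSO}_{12}$, and $\tG$ is the corresponding Levi subgroup of type $D_6$ in $E_7$.

The coroot of the highest root $\theta$ gives a grading $\tg=\bigoplus_{i=-2}^2\tg_i$, with $\tg_{\pm2}=Fe_{\pm\theta}$. It defines the Heisenberg parabolic $P=MN$, with opposite $M\bar N$. We have $G=M/\theta^\vee(\mathbb G_m)$, and we regard $\Fg$ as the orthogonal complement of $\theta^\vee$ in $\tg_0$. Put $V=\tg_{-1}$ and $2d=\dim V$, so that $\delta_P=|\theta|^{d+1}$. The Weyl element $w$ of the $\SL_2$ attached to $\theta$ normalizes $M$ and acts trivially on $G$.

This $\SL_2$ lies in a subgroup $G_2$, which belongs to a well-known dual pair (see \cite{MS97}):
$$\tg=\mathrm{Lie}(G_2)\oplus\Fk\oplus(7\otimes J),\qquad \Fg=\mathfrak{sl}_2\oplus\Fk\oplus(\Ad\otimes J),\qquad V=\Sym^3\oplus(\mathrm{std}\otimes J).$$
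Here $J$ is the traceless part of a split cubic Jordan algebra, and $\dim J=d-2$. Let $(e_H,h_H,f_H)$ be a principal $\mathfrak{sl}_2$-triple in $\Fk$. Under it, $J=\Sym^{2a_1}\oplus\Sym^{2a_2}$. We denote the weight spaces of $h_H$ by $\tg(i)$, $V(i)$, and so on; all weights are even.

Put $\widetilde U=\exp\tg(>0)$ and $\tH=G_2\ltimes\widetilde U$. The linear form $\la f_H,\cdot\ra$ integrates to a homomorphism $\tH\to\mathbb G_a$, and composing with $\psi$ gives a character $\psi_H$. It is trivial on $G_2$ and on $N_H=\tH\cap N$. The image of $M_H=\tH\cap M$ in $G$ is $H=H_0\ltimes U$, with $H_0=\PGL_2$. We write $X=H\back G$. The subspace
$$L=\widetilde\Fh\cap V=\Sym^3\oplus(\mathrm{std}\otimes J(>0))$$
has dimension $d$.

The centralizer $G_0$ of $h_H$ in $G$ has adjoint group $\PGL_2^3$, in which $H_0$ is diagonal, and $V(0)$ is the tensor product of the three standard representations. Choose a Borel subgroup $B_0'$ of $G_0$ whose three components are distinct, and put $B'=B_0'\bar U$. Then $H\cap B'=1$, the set $HB'$ is open, and $\Fg=\Fh\oplus\Fb'$. In particular $\dim H=\dim N_0$.

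\subsection{The multiplicity formula}
For a quasi-character $\Theta$, let $c_\Theta(t)$ be its regular germ at a semisimple element $t$. Put $D^H(t)=|\det(1-\Ad\,t)_{\Fh/\Fh_t}|$ and
$$m_{geom}(\Theta)=c_\Theta(1)+\frac12\sum_{T_E}\int_{T_E}D^H(t)c_\Theta(t)\,dt.$$
The sum is over the classes of anisotropic maximal tori of $H_0$, each of volume $1$. The \emph{multiplicity formula} states that $m(\pi)=m_{geom}(\Theta_\pi)$ for tempered $\pi$. For the first three groups it is proved in \cite{Wan16} and \cite[\S9]{WZ1}, together with its analogue for $G_D$. Only germs at compact elements occur in it, so it implies that $m$ is constant on each family.

\subsection{The intertwining operator and the root number}
Put $\nu=(d+1)/2$. For a smooth representation $\sigma$ of $G$, let $I(\sigma,s)$ be the space of smooth functions $\varphi:\tG\to\sigma$ with $\varphi(nmg)=|\theta(m)|^{s+\nu}\sigma(m)\varphi(g)$. Suppose that $\sigma$ is unitary and that its matrix coefficients are $O(\Xi^G)$. For $s>0$, the integrals
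$$\CM(s)\varphi(g)=\int_N\varphi(wng)\,dn,\qquad \CB_{s,\sigma}(\varphi)=\int_{P\back\tG}(\CM(s)\varphi(g),\varphi(g))\,dg$$
converge absolutely \cite[II.4, IV.2]{W03}. They define an operator $I(\sigma,s)\to I(\sigma,-s)$ and a Hermitian form. We put $\CB_\sigma=\CB_{1/2,\sigma}$.

Let $\pi$ be generic and tempered. The two representations in the Langlands--Shahidi method for $M$ restrict on $\widehat G$ to $\rho_X$ and to the trivial representation. Let $\gamma(s,\pi)$ be the first $\gamma$-factor. The second is $\gamma(2s)$, where Tate's factor $\gamma(s)$ is positive on $(0,1)$ and vanishes at $0$. We use the following facts from \cite[Theorem 3.5 and \S7]{Sha90}, \cite{HM07} and \cite{HO13}.
\begin{enumerate}
\item[(a)] $\gamma(s,\pi)$ is holomorphic for $\mathrm{Re}\,s<1$, nonzero for $\mathrm{Re}\,s>0$, and real on $\mathbb R$. Also $\gamma(s,\pi)\gamma(1-s,\pi)=1$. So $\epsilon(\pi)=\gamma(\frac12,\pi)$ is a sign, and by continuity it is constant on families.
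\item[(b)] Let $\chi$ be a generic character of $N_0\bar N$ and $\lambda$ a Whittaker functional on $\pi$. The Jacquet integral $\lambda_s(\varphi)=\int_{\bar N}\lambda(\varphi(x))\bar\chi(x)dx$ is entire and spans the Whittaker functionals on $I(\pi,s)$. We have $\lambda_{-s}\circ\CM(s)=C(s,\pi)\lambda_s$, where
\begin{equation}\label{local coeff}
C(s,\pi)\doteq\omega_\pi(z_0)\,\gamma(s,\pi)^{-1}\gamma(2s)^{-1}.
\end{equation}
The central element $z_0\in G$ compares $w$ with Shahidi's representative. We will see in Section 3 that $z_0=1$.
\item[(c)] $C(s,\pi)^{-1}\CM(s)$ is holomorphic at $s=0$. If $s>0$ and $C(s,\pi)\ne0$, then $I(\pi,s)$ is irreducible.
\end{enumerate}

\subsection{The depth projector}
Let $r$ be an integer so large that $\exp$ identifies the Moy--Prasad groups $G_{x,r+}$ with their Lie algebras. We write $\int_{\le r}$ for the integral over representations of depth at most $r$. We use the following results of \cite[\S\S1 and 8]{BKV16}. The distribution $E_r(\varphi)=\int_{\le r}\tr\,\pi(\varphi)d\mu(\pi)$ is stable and is supported on $G_{r+}=\bigcup_xG_{x,r+}$. In the coordinate $\exp$, it is the Fourier transform of the characteristic function of the stable, open and closed set $\Fg^*_{-r}$. Hence there is a compact open neighborhood $\Omega$ of $0$ in $\Fc$ with
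$$\Fg^*_{-r}=\bp^{-1}(\varpi^{-r}\Omega).$$

\subsection{Idempotents}
For a compact open set $S\subset\Fg$ and large $n$, define a function supported near $1$ by
$$e_{n,S}(\exp Y)=\int_{\varpi^{-n}S}\psi(-\la\xi,Y\ra)\,d\xi.$$
Fix a small lattice $\Lambda_0$ and put $K_b=\exp(\varpi^b\Lambda_0)$. Let $b=n-a'$, where $a'$ is a large constant depending on $S$. Then $\varpi^{-n}S$ is a finite union of cosets $\CC$ of $(\varpi^b\Lambda_0)^\perp$. For large $n$, each coset gives a character $\exp Y\mapsto\psi(\la\xi,Y\ra)$ of $K_b$, where $\xi\in\CC$. The function $e_{n,S}$ is the sum of the corresponding idempotents $e_\CC$. Comparing characters on $K_b\cap gK_bg^{-1}$ gives
\begin{equation}\label{intertwine}
e_{n,S'}*\delta_g*e_{n,S}\neq0\ \Longrightarrow\ \Ad(g)S\cap S'\ne\emptyset.
\end{equation}
The Plancherel formula and Section 2.5 give
\begin{equation}\label{planch}
\int\tr\,\pi(e_{n,S})d\mu=\vol(\varpi^{-n}S),\qquad\int_{\le r}\tr\,\pi(e_{n,S})d\mu=\vol(\varpi^{-n}S\cap\Fg^*_{-r}).
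\end{equation}

The next lemma replaces Kirillov's character formula, which can fail when $p=2$.

\begin{lem}\label{kirillov}
Let $K=\exp\Lambda$ be small, $S$ be $K$-invariant, and $n$ be large. Let $\tau$ be a finite-dimensional representation of $K$ with $\tau(e_{n,S})=1$. Then $\Theta_\tau\circ\exp$ is a linear combination of the functions $\psi(\la\xi,\cdot\ra)$ with $\xi\in\varpi^{-n}S$.
\end{lem}

\begin{proof}
Let $Y\in\varpi^b\Lambda_0$ and $Z\in\Lambda$. The Campbell--Hausdorff formula gives
$$\log(e^Ye^Z)=Y+Z+[Z,W]+O(\varpi^{2b}),\qquad W=O(\varpi^b).$$
Conjugation by $e^W$ removes the term $[Z,W]$. Since $2b-n$ is large, the error term acts trivially on $\tau$. Hence $\Theta_\tau(e^Ye^Z)=\Theta_\tau(e^{Y+Z})$. It follows that $\Theta_\tau(e^Z)=\int e_{n,S}(e^Y)\Theta_\tau(e^{Y+Z})dY$, which is the assertion.
\end{proof}

\section{Positivity of the intertwining operator}
In this section we prove Theorem \ref{positivity}. Let $\mathcal S(X)$ be the representation compactly induced from $\psi_H$, and let $L^2(X)$ be its completion.

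\subsection{The unfolding}
The representation $L^2(H_0\back G_0)$ is tempered, because each of the three factors $\SL_2$ acts properly on $H_0\back G_0$. The untwisted space $L^2(H\back G)$ is parabolically induced from it, and so is tempered as well. By \cite{CHH88}, the matrix coefficients of $C_c^\infty(H\back G)$ are $O(\Xi^G)$. They dominate those of $\mathcal S(X)$. So the form $\CB$ is defined for both representations.

\begin{prop}\label{unfold}
$\CB_{\mathcal S(X)}\geq0$.
\end{prop}

\begin{proof}
Put $P_H=\tH\cap P=M_HN_H$. The group $\theta^\vee(\mathbb G_m)$ acts on $\mathrm{Lie}(N_H)$ with $d$ weights equal to $1$ and one weight equal to $2$. Hence
$$\delta_{P_H}=|\theta|^{d/2+1}=|\theta|^{1/2+\nu}.$$
We identify $\varphi\in I(\mathcal S(X),\frac12)$ with the scalar function $g\mapsto\varphi(g)(1)$. It satisfies $\varphi(nmg)=\delta_{P_H}(m)\psi_H(m)\varphi(g)$ for $n\in N$ and $m\in M_H$. Since $w\in G_2$, the set $P_HwN_H$ is open and dense in $\tH$. So we may define
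$$T\varphi(g)=\int_{P_H\back\tH}\varphi(hg)\overline{\psi_H(h)}\,dh=\int_{N_H}\varphi(wng)\,dn.$$
Then $\int_{N_H\back N}T\varphi(ng)dn=\CM(\frac12)\varphi(g)$. Therefore
$$\int_{\tH\back\tG}|T\varphi|^2=\int_{P_H\back\tG}T\varphi\cdot\bar\varphi=\int_{NM_H\back\tG}\CM(\tfrac12)\varphi\cdot\bar\varphi=\CB_{\mathcal S(X)}(\varphi).$$
To justify this, replace $\varphi$ by $|\varphi|$ and $\psi_H$ by $1$. The same computation gives $\CB_{C_c^\infty(H\back G)}(|\varphi|)$, which is finite. So Fubini's theorem applies.
\end{proof}

\subsection{The support of $L^2(X)$}
The following lemma is a variant of results in \cite[\S6.4]{SV17} and \cite[\S5]{Wan16}. We prove it in order to cover all four models.

\begin{lem}\label{weak}
If $\pi$ is irreducible, tempered and distinguished, then it is weakly contained in $L^2(X)$.
\end{lem}

\begin{proof}
Let $\ell$ be a nonzero $(H,\psi_H)$-equivariant functional, and put $\phi_u(g)=\ell(\pi(g)u)$. Let $T'$ be a split maximal torus of $B_0'$. Let $T^+\subset T'$ be defined by $|\alpha(a)|\ge1$ for all roots $\alpha$ of $B'$.

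By the Iwasawa decomposition and the Cartan decomposition of the trilinear model \cite[Proposition 4.4(1)]{Wan16}, $G$ is a union of sets $Ha\mathcal K$. Here $\mathcal K$ is compact, and $a\in T'$ satisfies these inequalities for the roots of $B_0'$. Let $\alpha$ be a simple root of $B'$ outside $G_0$. Then $\Fg_{-\alpha}$ is the $B_0'$-stable line in an irreducible summand of $\Fu/[\Fu,\Fu]$. As $H_0B_0'$ is dense in $G_0$, the character $\psi_H$ is nontrivial on this line. So $\phi_u$ vanishes on $Ha\mathcal K$ when $|\alpha(a)|$ is small. After enlarging $\mathcal K$, it is supported on $HT^+\mathcal K$.

For $a\in T^+$, conjugation by $a^{-1}$ keeps small subgroups of $B'$ small. Since $HB'$ is open, this has two consequences. First, for $k\in\mathcal K$, the value $\phi_u(ak)$ is a matrix coefficient against a fixed smooth vector. So it is $O(\delta_{B'}(a)^{-1/2}(1+\log\|a\|)^c)$ for some $c$. Second, the image of $Ha\mathcal K$ in $X$ has volume $O(\delta_{B'}(a))$.

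Let $X_R$ be the image in $X$ of $\{g:\log\|g\|\le R\}$. If $Ha\mathcal K$ meets $X_R$ and $a\in T^+$, then $\log\|a\|=O(R)$. This follows by evaluating at $a$ the rational characters of $G$, and a regular $B'$-eigenfunction on $X$ of strictly dominant weight. Hence $\int_{X_R}|\phi_u|^2$ grows at most polynomially in $R$.

Fix a small compact open subgroup $K'$. Let $\iota_R:\pi^{K'}\to L^2(X)^{K'}$ be the map $u\mapsto1_{X_R}\phi_u$, scaled to have Hilbert--Schmidt norm $1$. By polynomial growth, there is a sequence $R\to\infty$ along which every shell $X_{R+c}-X_{R-c}$ carries a vanishing proportion of the mass. Along it, $\iota_R$ asymptotically commutes with each Hecke operator. Since $\pi^{K'}$ is irreducible, the norm of a Hecke operator on $\pi$ is at most its norm on $L^2(X)$.
\end{proof}

\subsection{Proof of Theorem \ref{positivity}}
(1) Fix a compact open subgroup of $\tG$. Its fixed vectors in $I(\sigma,\frac12)$ form a finite sum $\bigoplus_i\sigma^{K_i}$, and on this sum $\CB_\sigma$ is given by a matrix $(\sigma(\phi_{ij}))$. The functions $\phi_{ij}$ are independent of $\sigma$, are invariant on both sides under an open subgroup, and are integrable against $\Xi^G$. So they lie in the reduced $C^*$-algebra of $G$. The matrix is positive on $L^2(X)$ by Proposition \ref{unfold}. It is then positive on $\pi$ by Lemma \ref{weak}.

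(2) Let $\pi=I(\sigma_\lambda)$ be generic, with $\lambda$ in general position. A Weyl element of $\tG$ that stabilizes the inducing data must fix pointwise the hyperplane of unramified characters coming from $G$. So the stabilizer has order at most $2$.

By (a) and \eqref{local coeff}, the scalar $\CM(-s)\CM(s)=C(s,\pi)C(-s,\pi)$ has a pole at $s=0$. So one of the rank-one Plancherel factors vanishes at $\sigma_\lambda$. The $R$-group is therefore trivial, and $I(\pi,0)$ is irreducible \cite{Sil78}. At $s=0$, the operator $C(s,\pi)^{-1}\CM(s)$ is thus a scalar. It preserves $\lambda_0$, so the scalar is $1$.

For $0<s<\frac12$, the number $C(s,\pi)$ is real and has sign $\omega_\pi(z_0)\epsilon(\pi)$. By (c), the form $\CB_{s,\pi}$ is nondegenerate there. By continuity, $C(s,\pi)^{-1}\CB_{s,\pi}$ is positive definite on $[0,\frac12)$. Letting $s\to\frac12$, we get $\omega_\pi(z_0)\epsilon(\pi)\CB_\pi\ge0$.

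It remains to show that $z_0=1$. This is clear if $G$ is adjoint. In the second row of the table, let $\pi$ be induced from a unitary character $\chi$ of $T$ in general position. Its character vanishes near the regular elements of each $T_E$, so $m(\pi)=1$ by the multiplicity formula. Choose from each pair of opposite weights of $\rho_X$ the one that is positive on the factor $\GL_2$. Their sum is $4\alpha^\vee$, where $\alpha$ is the root of that factor. So $\epsilon(\pi)=\chi(\alpha^\vee(-1))^4=1$. By (1), $\omega_\pi(z_0)=1$ for all such $\pi$, and hence $z_0=1$. \qed

\section{A family of quadratic forms}
In this section we prove the Lie algebra version of Conjecture \ref{conj}(1).

\subsection{The sign $\epsilon(\xi)$}
Define a symplectic form on $V$ by $[v,v']=\la v,v'\ra_Ve_{-\theta}$. For $\xi\in\Fg$ put $Q_\xi(v)=\frac12\la v,\xi v\ra_V$, and define $\Phi:V\to\Fg$ by $\la\xi,\Phi(v)\ra=Q_\xi(v)$.

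Let $G^{sc}$ be the simply connected cover of the derived group of $G$. Its weights on $V$ form $d$ pairs $\pm\lambda$. No weight is proportional to a root, or to a weight in another pair. So for each root $\alpha$ there is a set $\Sigma$ of representatives of the pairs that is stable under $s_\alpha$. This has two consequences. The product $\prod_\Sigma\lambda$ extends to an invariant polynomial $\Pf$ on $\Fg$, and $\frac12\sum_\Sigma\lambda$ is a weight of $G^{sc}$.

If $\Pf(\xi)\neq0$, then $Q_\xi$ is nondegenerate, with trivial signed discriminant. Its Weil index $\epsilon(\xi)$ is $1$ if $Q_\xi$ is hyperbolic, and $-1$ otherwise. It does not change when $Q_\xi$ is scaled.

\subsection{The moment image}
Put $\CY=f_H+\Fh^\perp$. Since $\Fg=\Fh\oplus\Fb'$, the space $\CY$ contains exactly one element of $\Fb'$ with any given image in the Cartan subalgebra.

\begin{lem}\label{torsor}
There are a dense open subvariety $\Fc^\circ\subset\Fc$ and a quaternion algebra $\CD$ over it with the following properties.
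\begin{enumerate}
\item The fiber of $\CY$ over a point $y$ of $\Fc^\circ$ is an $H$-torsor. It has a rational point if and only if $\CD_y$ splits.
\item Every element of this fiber is regular semisimple, has $\Pf\neq0$, and lies in an $H(\bar F)$-conjugate of $\Fb'$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $U$ acts freely on $\CY$, with slice $\CY\cap(f_H+\Fg^{e_H})$. The slice is $f_H+\Fk^{e_H}+\Ad\otimes J^{e_H}$, which is isomorphic to $\Fk^{e_H}\times\mathfrak{sl}_2\times\mathfrak{sl}_2$. So $\CY/\!/H$ is an affine space. Its coordinates are those of $\Fk^{e_H}$ and the Gram matrix of the two vectors in $\mathfrak{sl}_2$.

For the usual contracting action of $\mathbb G_m$, their degrees are the degrees of $\Fk$ together with $2a_1+2$, $a_1+a_2+2$ and $2a_2+2$. In each row of the table, these are the degrees of $\Fg$. The graded map $\CY/\!/H\to\Fc$ is dominant, so its Jacobian is a nonzero constant, and it is an isomorphism.

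The pairs of vectors with a given nondegenerate Gram matrix form a $\PGL_2$-torsor. It has a rational point exactly when the Clifford algebra $\CD_y$ of the Gram matrix splits. This proves (1). After shrinking $\Fc^\circ$, part (2) holds because each geometric fiber meets $\Fb'$.
\end{proof}

\begin{prop}\label{lie}
After shrinking $\Fc^\circ$, the following holds for all $\xi\in\Fg$ with $\bp(\xi)\in\Fc^\circ$:
$$\epsilon(\xi)=1\iff\bp(\xi)\in\bp(\CY(F)).$$
\end{prop}

\begin{proof}
We make three observations. The first two hold over any extension field of $F$.

(i) \emph{The Clifford invariant of $Q_\xi$ depends only on $\bp(\xi)$.} Two elements with the same image are geometrically conjugate under $G^{sc}$. So their forms differ by a cocycle in a maximal torus of $G^{sc}$. The map from this torus to $\mathrm{SO}(Q_\xi)$ lifts to $\mathrm{Spin}(Q_\xi)$, because $\frac12\sum_\Sigma\lambda$ is a weight. A twist by such a cocycle preserves the Clifford invariant.

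(ii) \emph{If $\xi\in\CY$, then $Q_\xi$ is hyperbolic.} For $v\in L$, the element $\Phi(v)$ is a fixed multiple of the $\Fg$-component of $[v,[v,e_\theta]]\in[\widetilde\Fh,\widetilde\Fh]$. So $\Phi(v)\in\Fh$, and $Q_\xi(v)=\la f_H,\Phi(v)\ra=0$. Recall that $\dim L=d$.

(iii) \emph{$\epsilon(\xi)=-1$ on a nonempty open subset of $\Fg(F)$.} Let $E/F$ be a quadratic field extension. Take $\xi\in\Fg(0)$ whose three components in $\mathfrak{sl}_2$ are multiples $x_1,x_2,x_3$ of a traceless element of $E$. The space $V(>0)$ is isotropic, so $Q_\xi$ is Witt equivalent to its restriction to $V(0)$. This restriction is a sum of four forms $c_{\pm\pm}(x_1\pm x_2\pm x_3)N_{E/F}$, where the $c_{\pm\pm}$ are nonzero constants. Near a zero of one of the four linear forms, we can change its class modulo norms and keep the other three classes fixed. This changes $\epsilon(\xi)$.

Let $\beta\in\mathrm{Br}(F(\Fc))$ be the Clifford invariant of $Q_\xi$ along a Kostant section. By (i), (ii) and Lemma \ref{torsor}, it splits over the function field of the conic of $\CD$. By Witt's theorem, $\beta$ is trivial or equal to $[\CD]$. By (i) and (iii) it is not trivial. So $\beta=[\CD]$ on a dense open subvariety. Now specialize, and use (i) and Lemma \ref{torsor} again.
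\end{proof}

We may therefore regard $\epsilon$ as a function on $\Fc$, defined almost everywhere. Put
$$\Omega^+=\{y\in\Omega\cap\Fc^\circ:\epsilon(y)=1\}.$$

\subsection{The dual form}
Let $f\in\Fg$ be a sum of root vectors for the negative simple roots. Let $\eta_0\in\tg_1=V^*$ be a highest weight vector, of weight $\lambda_0$. Let $Q_\xi^\vee$ be the form on $V^*$ dual to $Q_\xi$.

\begin{lem}\label{dual}
The function $\Pf(\xi)Q^\vee_\xi(\eta)$ is a polynomial, and it is nonzero at $(f,\eta_0)$.
\end{lem}

\begin{proof}
Identify $V^*$ with $V$. Then $Q^\vee_\xi(\eta)$ is a constant multiple of $\la\eta,\xi^{-1}\eta\ra_V$. The endomorphism $\Pf(\xi)\xi^{-1}$ is regular where $\Pf\neq0$. By diagonalizing, we see that it is also regular on the regular semisimple set. The remaining set has codimension at least $2$, so the function is a polynomial.

Let $P_0(\xi)=\Pf(\xi)\la\eta_0,\xi^{-1}\eta_0\ra_V$. It has degree $d-1$, and in each row $\la\lambda_0,2\rho^\vee\ra=d-1$. So $P_0$ is invariant under $\xi\mapsto t\,\Ad(\rho^\vee(t))\xi$. This action contracts $f+\Fb$ to $f$, so $P_0$ is constant on $f+\Fb$.

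Let $t\in\mathrm{Lie}(T)$ be a general point of the hyperplane $\lambda_0=0$. Write $f+t=\Ad(\bar n)t$, with $\bar n$ in the unipotent group opposite to $N_0$. Expand $\eta_0$ in eigenvectors of $f+t$. Only the weights $\pm\lambda_0$ contribute to $P_0(f+t)$, and they contribute equally. So $P_0(f+t)$ is a nonzero multiple of $\la\eta_0,\bar n\eta_0\ra_V$.

By the Bruhat decomposition, a Borel subalgebra that meets $f+\Fb$ is opposite to $\Fb$. This applies to $\Ad(\bar n)\Fb$, and hence $\la\eta_0,\bar n\eta_0\ra_V\ne0$.
\end{proof}

\section{Microlocal test vectors}
This section applies to $G$ and, for unipotent $R$, also to $\tG$. Let $R$ be a maximal unipotent subgroup or a conjugate of $H$. Let $\xi_0$ be a regular element such that $\la\xi_0,\cdot\ra|_\Fr$ integrates to a homomorphism $l:R\to\mathbb G_a$. Put $\chi_n=\psi(\varpi^{-n}l)$. We call $(R,\xi_0)$ \emph{proper} if the set
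$$\{h\in R:\Ad(h)\CU\cap\CU\ne\emptyset\}$$
shrinks to $\{1\}$ as the neighborhood $\CU\subset\Fg$ shrinks to $\xi_0$.

\begin{lem}\label{proper}
The pair $(N_0,f)$ is proper. So is $(H,\xi_0)$, for $\xi_0\in\CY(F)$ with $\bp(\xi_0)\in\Fc^\circ$.
\end{lem}

\begin{proof}
Let $\Ad(h)\xi_1=\xi_2$, where $\xi_1$ and $\xi_2$ are within distance $\delta$ of the base point.

In the first case, write $\Ad(h)=1+A$. The identity $\Ad(h)\ad(\xi_1)=\ad(\xi_2)\Ad(h)$ gives $[\ad f,A]=O(\delta(1+\|A\|))$. For the principal $\mathfrak{sl}_2$, the element $A\in\mathrm{End}(\Fg)$ has only positive weights. A lowering operator is injective on such elements, so $\|A\|=O(\delta)$.

In the second case, pass to a finite extension of $F$. By Lemma \ref{torsor}(2), we may assume that $\xi_0\in\Fb'$. Each $\xi_i$ lies in a unique Borel subalgebra $\Fb_i$ near $\Fb'$. The images of $\xi_1$ and $\xi_2$ in the abstract Cartan subalgebra are Weyl conjugate and close to one regular element, so they are equal. Hence $\Ad(h)\Fb_1=\Fb_2$. The orbit map of $H$ at $\Fb'$ is an open immersion into the flag variety. So $h$ is close to $1$.
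\end{proof}

\begin{prop}\label{micro}
Let $(R,\xi_0)$ be proper. There are arbitrarily small groups $K=\exp\Lambda$, neighborhoods $\omega_0$ of $\bp(\xi_0)$, and sections $\mathbf s:\omega_0\to\xi_0+\Fr^\perp$ of $\bp$ through $\xi_0$, with the following properties.

For compact open $\omega\subset\omega_0$, the set $S=S(\omega)=\Ad(K)\mathbf s(\omega)$ is compact and open. For large $n$, let $k_{n,\omega}(\pi)$ be the dimension of the $(K\cap R,\chi_n)$-eigenspace in $\pi(e_{n,S})\pi$. Then:
\begin{enumerate}
\item There is $D_n>0$, independent of $\omega$, such that $\tr\,\pi(e_{n,S})=D_nk_{n,\omega}(\pi)$ for admissible $\pi$. The image under $\bp$ of the measure $d\xi$ on $\varpi^{-n}S$ is $D_n\,dy$ on $\varpi^{-n}\omega$.
\item Let $R$ be unipotent and $\pi$ smooth. Then $k_{n,\omega}(\pi)\le\dim\pi_{R,\chi_n}$. Every nonzero $K$-stable subspace of $\pi(e_{n,S})\pi$ has nonzero image in $\pi_{R,\chi_n}$.
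\item If $R$ is conjugate to $H$ and $n$ is even, then $k_{n,\omega}(\pi)\le m(\pi)$ for almost every $\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
Properness gives $\Fr\cap\Fg_{\xi_0}=0$. Since $\dim R=\dim N_0$, the space $\Fr$ is Lagrangian in $\Fg/\Fg_{\xi_0}$. So $\bp$ is submersive on $\xi_0+\Fr^\perp$ at $\xi_0$, and an analytic section $\mathbf s$ exists. The map $(k,y)\mapsto\Ad(k)\mathbf s(y)$ is a submersion, so $S$ is open.

Choose a small lattice $\Lambda_0$ that is the sum of its intersections with $\Fr$, with $\Fg_{\xi_0}$ and with a complement. Put $\Lambda=\varpi^a\Lambda_0$ with $a$ large, and take $\omega_0$ small. Then
\begin{equation}\label{adapted}
\Fr\cap(\Lambda+\Fg_\sigma)=\Fr\cap\Lambda\qquad\text{for all }\sigma\in\mathbf s(\omega_0).
\end{equation}

(1) Let $\sigma\in\varpi^{-n}\mathbf s(\omega_0)$. Let $\Gamma\subset\Fr^*$ be the image of $\Lambda$ under $Y\mapsto\la\sigma,[Y,\cdot]\ra$. This lattice does not depend on $\sigma$. For large $n$ it contains the dual lattice of $\Lambda\cap\Fr$; let $D_n$ be the index. By \eqref{adapted} and the Lagrangian property, $D_n$ is the Liouville volume of $\Ad(K)\sigma$. This proves the assertion about measures.

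By Hensel's lemma, the map $k\mapsto(\Ad(k)\sigma-\sigma)|_\Fr$ sends Haar measure on $K$ to Haar measure on $\Gamma$. So in every $K$-orbit in $\varpi^{-n}S$, the proportion of points that restrict to $\chi_n$ on $\Lambda\cap\Fr$ is $1/D_n$. In Lemma \ref{kirillov}, the coefficients are constant on $K$-orbits. Hence, for every $\tau$ as in that lemma,
\begin{equation}\label{dimension}
\dim\tau=D_n\dim\tau^{K\cap R,\chi_n}.
\end{equation}
This finishes the proof of (1).

Next we claim that
\begin{equation}\label{support}
h\in R,\quad e_{n,S}*\delta_h*e_{n,S}\ne0\quad\Longrightarrow\quad h\in K.
\end{equation}
By \eqref{intertwine}, we have $\Ad(hk_1)\sigma=\Ad(k_2)\sigma$ for some $k_1,k_2\in K$ and $\sigma\in\mathbf s(\omega)$. By properness $h$ is close to $1$, so $k_2^{-1}hk_1=\exp Z$ with $Z\in\Fg_\sigma\cap\Lambda_0$. As $K$ is normal in $\exp\Lambda_0$, we get $\log h\in Z+\Lambda$. Then \eqref{adapted} gives $h\in K$.

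(2) Let $u$ be a nonzero $(K\cap R,\chi_n)$-eigenvector in $\pi(e_{n,S})\pi$. For every large compact subgroup $R_1\subset R$, the claim \eqref{support} gives
$$\pi(e_{n,S})\int_{R_1}\bar\chi_n(h)\pi(h)u\,dh=\vol(K\cap R)\,u\ne0.$$
So $u$ has nonzero image in $\pi_{R,\chi_n}$. By \eqref{dimension}, every nonzero $K$-stable subspace contains such a vector $u$.

(3) Since $n$ is even, $(R,\chi_n)$ is conjugate to $(H,\psi_H)$. Let $e$ be the idempotent that projects onto the eigenspace defining $k_{n,\omega}$. By \eqref{support}, the map $\phi\mapsto\int_R\chi_n(h)\phi(h^{-1}\,\cdot)dh$ is a multiple of an isometry from $\bar e*C_c^\infty(G)$ into $L^2(X)$. The closure of the source is the direct integral of the representations $k_{n,\omega}(\pi)\,\pi$ with respect to $\mu$. By \cite{Ber88}, the multiplicity of $\pi$ in $L^2(X)$ is at most $m(\pi)$ almost everywhere.
\end{proof}

\section{The mass of the root numbers}
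In this section we compute the right side of Theorem \ref{mass} exactly. The multiplicity formula for $E_7$ is not needed here.

\subsection{The kernel of the intertwining operator}
Write $x=\exp(v+ze_{-\theta})\in\bar N$, with $v\in V$. For general $x$, define $m(x)\in M$ by $x\in Nm(x)^{-1}wN$. We use the same symbol for its image in $G$.

\begin{lem}\label{bruhat}
Let $b$ be large. Then $m(x)\in K_b$ if and only if $\Phi(v)/z\in\varpi^b\Lambda_0$. In that case $|\theta(m(x))|=|z|^2$, and $\log m(x)\equiv\Phi(v)/z$ modulo $\varpi^{2b}\Lambda_0$.
\end{lem}

\begin{proof}
Over $\bar F$, a general $v$ is $M$-conjugate to a sum of two root vectors whose roots add up to $-\theta$. So we may compute in $\SL_3$, with $v=v_1E_{21}+v_2E_{32}$ and $e_{-\theta}=E_{31}$. Put $\tau=v_1v_2/2$ and $u=(z+\tau)/(z-\tau)$. The Bruhat decomposition gives
$$m(x)=\mathrm{diag}(z-\tau,\ u,\ (z+\tau)^{-1}).$$
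So $\theta(m(x))=z^2-\tau^2$, and the image of $m(x)$ in $G$ is $\beta^\vee(u)$, where $\beta^\vee(u)=\mathrm{diag}(1,u,u^{-1})$. A direct computation gives $\Phi(v)=2\tau\beta^\vee$ in $\Fg$.

Each of the two conditions forces $u$ to be close to $1$, as one sees from the eigenvalues in the adjoint representation. In that range,
$$\log m(x)=\frac{\Phi(v)}z\sum_{j\ge0}\frac{(\tau/z)^{2j}}{2j+1},$$
and $(\tau/z)^2$ is a constant multiple of $\la\Phi(v),\Phi(v)\ra/z^2$. The lemma follows.
\end{proof}

\subsection{The average of the local coefficient}
\begin{prop}\label{average}
There is a neighborhood $\CU$ of $f$ in $\Fg$ with the following property. For every compact open $S\subset\CU$ and all large even $n$, only generic $\pi$ have $\pi(e_{n,S})\ne0$, and
$$\int\epsilon(\pi)\,\tr\,\pi(e_{n,S})\,d\mu(\pi)=\int_{\varpi^{-n}S}\epsilon(\xi)\,d\xi.$$
\end{prop}

\begin{proof}
Choose a small lattice $\widetilde\Lambda_0\subset\tg$ that is compatible with the grading and with $\tg_0=\Fg\oplus F\theta^\vee$. Put $\Lambda_0=\widetilde\Lambda_0\cap\Fg$, $\widetilde K_b=\exp(\varpi^b\widetilde\Lambda_0)$ and $\bar N_b=\bar N\cap\widetilde K_b$.

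The element $f+\eta_0$ is regular nilpotent in $\tg$. Apply Proposition \ref{micro} to $(N_0\bar N,f+\eta_0)$. This gives a group $\widetilde K\subset\widetilde K_0$ and a neighborhood $\widetilde S$ of $f+\eta_0$. Choose a compact $\CU$ so small that three conditions hold:
\begin{itemize}
\item $\CU+\eta_0\subset\widetilde S$;
\item $\CU$ lies in a neighborhood $S(\omega)$ attached to $(N_0,f)$;
\item the polynomial of Lemma \ref{dual} has constant absolute value on the product of $\CU$ and a neighborhood of $\eta_0$.
\end{itemize}
The second condition and Proposition \ref{micro}(2) give the assertion about genericity.

Let $b=n-a'$ with $a'$ a large constant, let $\CC\subset\varpi^{-n}S$ be a coset as in Section 2.6, and put $\eta=\varpi^{-n}\eta_0$. The coset $\CC$ and the vector $\eta$ define a character $\widetilde\chi$ of $\widetilde K_b$, which is trivial on $N\cap\widetilde K_b$.

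\emph{Step 1: an eigenvector of $\CM(s)$.} Let $u\in\pi(e_\CC)\pi$. Let $\varphi_s\in I(\pi,s)$ be the $(\widetilde K_b,\widetilde\chi)$-eigenvector that is supported on $P\widetilde K_b$ and has $\varphi_s(1)=u$. Define $\lambda_s$ and $C(s,\pi)$ using the character $\chi_n$ of $N_0\bar N$.

For $k\in\widetilde K$, the restriction of $k\varphi_s$ to $\bar N$ is supported in $\bar N_0'=\bar N\cap\widetilde K_0$ and does not depend on $s$. So $\lambda_s(k\varphi_s)=\lambda_{-s}(k\varphi_{-s})$. Hence $\lambda_{-s}$ vanishes on the $\widetilde K$-span of
$$\CM(s)\varphi_s-C(s,\pi)\varphi_{-s}.$$
This vector is fixed by $e_{n,\widetilde S}$, so it is zero by Proposition \ref{micro}(2).

We evaluate this identity at $1$. Write $wn'\in Nm(x)x$ for $n'\in N$, so that $dn'\doteq\delta_P(m(x))^{-1}dx$. For $\mathrm{Re}\,s$ large we obtain
$$C(s,\pi)u\doteq\int_{\bar N_b}|\theta(m(x))|^{s-\nu}\psi(\la\eta,v\ra)\,\pi(m(x))u\,dx.$$

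\emph{Step 2: integration over $\pi$.} Take the trace on $\pi(e_\CC)\pi$, and use $\int\tr(\pi(m)\pi(e_\CC))d\mu=e_\CC(m^{-1})$. With Lemma \ref{bruhat}, this gives
\begin{equation}\label{symbol}
\int C(s,\pi)\tr\,\pi(e_\CC)d\mu\doteq\int_\CC\int_{\bar N_b}|z|^{2s-d-1}\psi\Big(\frac{Q_\xi(v)}z+\la\eta,v\ra\Big)\,dv\,dz\,d\xi.
\end{equation}
All these integrals converge absolutely for $\mathrm{Re}\,s$ large. Here and below, the factors hidden in $\doteq$ may depend on $n$, but not on $\CC$.

By Weil's formula for the Fourier transform of a quadratic character, the integral of $\psi(Q_\xi(v)/z+\la\eta,v\ra)$ over the lattice in $V$ is a positive constant times
$$\epsilon(\xi)\,|z|^d\,|\Pf(\xi)|^{-1}\ \underset{\eta'}{\mathrm{avg}}\ \psi(-zQ_\xi^\vee(\eta')).$$
The average is over the translate by $\eta$ of the dual lattice. Thus $\varpi^n\eta'$ is close to $\eta_0$. By the choice of $\CU$,
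$$|Q^\vee_\xi(\eta')|=c\,q^{n(d+1)}|\Pf(\xi)|^{-1}\gg q^n$$
for a constant $c>0$. Since $a'$ is large, the integral over $z$ equals the complete Tate integral, which is $\doteq\gamma(2s)^{-1}|Q^\vee_\xi(\eta')|^{-2s}$. Hence \eqref{local coeff} and \eqref{symbol} give
$$\int\gamma(s,\pi)^{-1}\tr\,\pi(e_\CC)\,d\mu\doteq\int_\CC\epsilon(\xi)|\Pf(\xi)|^{2s-1}d\xi.$$
Both sides are holomorphic for $\mathrm{Re}\,s>\frac12$ and continuous at $s=\frac12$. Setting $s=\frac12$ and summing over $\CC$, we get the proposition up to a factor $\kappa_n>0$ on the right, which does not depend on $S$.

\emph{Step 3: $\kappa_n=1$.} For small general $t\in\mathrm{Lie}(T)$, the element $f+t$ lies in the interior of $\CU$. It is $G$-conjugate to $t$, and hence to a point of $\CY(F)$ over $\Fc^\circ$. Apply Proposition \ref{micro} at $f+t$, with the corresponding conjugate of $H$. This gives a set $S\subset\CU$ on which $\epsilon(\xi)=1$, by Proposition \ref{lie}.

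Almost every $\pi$ with $\pi(e_{n,S})\neq0$ is generic and distinguished. So it has $\epsilon(\pi)=1$ by Theorem \ref{positivity}. Comparing with \eqref{planch}, we get $\kappa_n=1$.
\end{proof}

\begin{cor}\label{root mass}
For all large even $r$,
$$\mu\{\pi\text{ generic}:\ \mathrm{depth}(\pi)\le r,\ \epsilon(\pi)=1\}=q^{r\dim B}\,\vol(\Omega^+).$$
\end{cor}

\begin{proof}
Apply Proposition \ref{micro} to $(N_0,f)$, with $\omega_0$ compact and $S(\omega_0)\subset\CU$. We may assume that $S(\omega_0)$ consists of regular elements. By uniqueness of Whittaker models, $k_{n,\omega}(\pi)\le1$, and it vanishes unless $\pi$ is generic.

Fix a generic $\pi$. For large $n$, Harish-Chandra's local character expansion computes $\tr\,\pi(e_{n,S(\omega_0)})$. Only the regular nilpotent orbit contributes, and its coefficient is nonzero \cite{Rod75}. So $k_{n,\omega_0}(\pi)=1$ for large $n$. Fatou's lemma, \eqref{planch} and Proposition \ref{micro}(1) now give
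$$\mu\{\pi\text{ generic}:\mathrm{depth}(\pi)\le r\}\le\liminf_{n\to\infty}\int_{\le r}k_{n,\omega_0}\,d\mu=\vol(\varpi^{-r}\Omega).$$

Fix an even $n_0$ such that $\omega=\varpi^{n_0}\Omega\subset\omega_0$, and put $n=r+n_0$. By \eqref{planch},
$$\int k_{n,\omega}\,d\mu=\int_{\le r}k_{n,\omega}\,d\mu=\vol(\varpi^{-r}\Omega).$$
So $k_{n,\omega}$ is almost everywhere the characteristic function of the generic representations of depth at most $r$. Apply Proposition \ref{average} to $S(\omega)$ and divide by $D_n$. This shows that the integral of $\epsilon(\pi)$ over these representations is $\int_{\varpi^{-r}\Omega}\epsilon(y)dy$. The corollary follows, because $\epsilon(y)$ is invariant under scaling.
\end{proof}

\section{The mass of the multiplicities}
In this section we prove Theorem \ref{mass}. Put $I_r=\int_{\le r}m(\pi)d\mu(\pi)$.

\begin{lem}\label{homogeneous}
For large $r$ we have $I_{r+2}=q^{2\dim B}I_r$.
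\end{lem}

\begin{proof}
The representations of depth at most $r$ lie in finitely many families. On compact elements, the character of $I(\sigma_\lambda)$ does not depend on $\lambda$. So on the compact elements, which contain its support, $E_r$ is a finite linear combination $\Theta_r$ of tempered characters. By the multiplicity formula, $I_r=m_{geom}(\Theta_r)$.

By Section 2.5, $\Theta_r$ is supported near $1$ up to conjugation, and
$$\Theta_{r+2}(\exp\varpi^2Y)=q^{2\dim G}\Theta_r(\exp Y).$$
Let $t=\exp Y$ be either $1$ or a regular element of some $T_E$. Let $\nu_t$ be half the dimension of a regular nilpotent orbit of $\Fg_t$. The homogeneity of nilpotent orbital integrals gives
$$c_{\Theta_{r+2}}(\exp\varpi^2Y)=q^{2\dim G-2\nu_t}c_{\Theta_r}(\exp Y).$$
For $t=1$ the factor is $q^{2\dim B}$.

For $t\ne1$, the algebra $\Fg_t(0)$ is a Cartan subalgebra, so $\dim\Fh_t=\nu_t+1$. The substitution $Y\mapsto\varpi^2Y$ multiplies $D^H(t)\,dt$ by $q^{-2(\dim H-\nu_t)}$. The total factor is $q^{2(\dim G-\dim H)}$, which is again $q^{2\dim B}$.
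\end{proof}

\begin{lem}\label{lower}
Let $\Omega'\subset\Omega^+$ be compact and open. Then $I_r\ge q^{r\dim B}\vol(\Omega')$ for all even $r$ that are large in terms of $\Omega'$.
\end{lem}

\begin{proof}
By Proposition \ref{lie}, every point of $\Omega'$ is the image of a point of $\CY(F)$. So we can write $\Omega'$ as a finite disjoint union of compact open sets $\omega_i$, to each of which Proposition \ref{micro} applies with $R=H$. Take $n=r$.

By \eqref{planch} and Proposition \ref{micro}(1), we have $\int_{\le r}k_{r,\omega_i}d\mu=q^{r\dim B}\vol(\omega_i)$. By \eqref{intertwine}, an irreducible $\pi$ has $k_{r,\omega_i}(\pi)\ne0$ for at most one $i$. So Proposition \ref{micro}(3) gives $\sum_ik_{r,\omega_i}\le m$ almost everywhere. Now integrate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
By Lemma \ref{homogeneous}, the number $q^{-r\dim B}I_r$ is the same for all large even $r$. By Lemma \ref{lower}, it is at least $\vol(\Omega')$ for every $\Omega'$. The set $\Omega^+$ is open, so the number is at least $\vol(\Omega^+)$. We conclude by Corollary \ref{root mass}.
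\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{main E7}}

\subsection{$L$-packets}
We now assume (L1) and the multiplicity formula. For a tempered packet $\Pi$ of $G$, let $\la1,\pi\ra$ be the dimension of the representation of the component group attached to $\pi\in\Pi$. Put
$$\Theta_\Pi=\sum_{\pi\in\Pi}\la1,\pi\ra\Theta_\pi,\qquad m(\Pi)=\sum_{\pi\in\Pi}\la1,\pi\ra m(\pi).$$
We use the following standard parts of (L1).
\begin{itemize}
\item Each packet has a unique generic member $\pi_0$, and $\la1,\pi_0\ra=1$. We put $\epsilon(\Pi)=\epsilon(\pi_0)$.
\item Tempered packets and their characters are induced from discrete packets of Levi subgroups, compatibly with conjugation and unramified twists.
\item If $\Theta_\Pi(\varphi)=0$ for all $\Pi$, then every stable distribution vanishes on $\varphi$ (compare \cite{Ar96}).
\end{itemize}
By \cite[\S9]{WZ1} and \cite[Remark 1.1]{WZ2}, the multiplicity formula and the character identity between $G$ and $G_D$ give $m(\Pi_\phi(G))+m(\Pi_\phi(G_D))=1$. In particular $m(\Pi)\in\{0,1\}$.

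The next lemma follows an argument of Shahidi \cite[\S9]{Sha90}.

\begin{lem}\label{stable}
For almost every packet we have $d\mu(\pi)=\la1,\pi\ra\,d\mu(\pi_0)$. For large $r$, its members either all have depth at most $r$ or all have depth greater than $r$.
\end{lem}

\begin{proof}
Let $\sigma$ and $\sigma'$ lie in one discrete packet of a Levi subgroup, and let $a(\lambda)$ be a trigonometric polynomial. Assign the value $a(\lambda)/\la1,\sigma\ra$ to $\sigma_\lambda$ and the value $-a(\lambda)/\la1,\sigma'\ra$ to $\sigma'_\lambda$, and push this function forward to the induced representations. Extend it by zero to the rest of Arthur's basis of tempered virtual characters. By the trace Paley--Wiener theorem \cite[\S3]{Ar93}, the result is the trace of some $\varphi\in C_c^\infty(G)$.

By construction, $\Theta_\Pi(\varphi)=0$ for all $\Pi$. So the stable distributions $\delta_1$ and $E_r$ vanish on $\varphi$. Write both of them using the Plancherel formula and let $a$ vary. The first gives the assertion about measures, and the second then gives the assertion about depth.
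\end{proof}

\begin{prop}\label{final}
Suppose that, for almost every tempered packet,
\begin{equation}\label{one way}
m(\Pi)\ne0\ \Longrightarrow\ \epsilon(\Pi)=1.
\end{equation}
Then $m(\Pi)=\frac12(1+\epsilon(\Pi))$ for every tempered packet.
\end{prop}

\begin{proof}
By \eqref{one way}, the function $\frac12(1+\epsilon(\Pi))-m(\Pi)$ is nonnegative almost everywhere. Integrate it against $d\mu(\pi_0)$ over the packets of depth at most $r$. By Lemma \ref{stable} and Theorem \ref{mass}, the integral is at most $0$ for all large even $r$. So the function vanishes almost everywhere. It is constant on each family of packets, and each family has positive measure. Hence it vanishes everywhere.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
We use two results of Wan and Zhang, which they prove under (L1) and the multiplicity formula. Consider the models
$$\GL_4\times\GL_2,\qquad\GL_6,\qquad\GSO_8\times\GL_2,\qquad\GSO_{12},$$
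in this order, where the first is Model 1 of \cite{WZ2}. Every model that is smaller than one of these, in their sense, occurs earlier in the list.
\begin{enumerate}
\item[(A)] \cite[Theorem 1.14]{WZ2} Part (1) of the conjecture for $\GL_6$ implies part (1) for $\GL_4\times\GL_2$.
\item[(B)] \cite[Theorem 1.10 and Proposition 1.7]{WZ2} Suppose that part (1) holds for all smaller models. Then both parts hold for every packet that is not discrete with $|\Pi_\phi(G)|=1$. For the remaining packets, parts (1) and (2) are equivalent.
\end{enumerate}

For $\PGL_6$, every tempered packet consists of one generic representation. So \eqref{one way} follows from Theorem \ref{positivity}. Proposition \ref{final} and (L2) then give the conjecture for $\PGL_6$. By (A), part (1) also holds for $\GL_4\times\GL_2$.

Next let $G=(\GSO_8\times\GL_2)/\GL_1$. A discrete packet with one element consists of a generic representation, so \eqref{one way} holds for almost all such packets by Theorem \ref{positivity}. For all other packets, it holds by (B) and (L2). Proposition \ref{final} gives part (1) for every packet, and then (B) gives part (2).

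Part (1) is now known for all models smaller than $\GSO_{12}$. The same argument therefore applies to $\mathrm{PGSO}_{12}$. \qed

\begin{rmk}
The proof also gives Conjecture \ref{conj} for the model $\GL_4\times\GL_2$. Wan and Zhang note that, by the theta correspondence, part (1) for $\GSO_{12}$ and $\GSO_8\times\GL_2$ implies part (1) for their models $\mathrm{GSp}_{10}$ and $\mathrm{GSp}_6\times\GL_2$ \cite[Remark 1.17]{WZ2}.
\end{rmk}

\subsection{The proof of Theorem \ref{main E7}}
Let $\Pi$ be a packet for which (L3) holds, and suppose that $\pi\in\Pi$ is distinguished. Then $\CB_\pi\ge0$ by Theorem \ref{positivity}(1), and $\epsilon(\Pi)\CB_\pi\ge0$ by (L3). Since $\CB_\pi\ne0$, we get $\epsilon(\Pi)=1$. So \eqref{one way} holds, and the theorem follows from Proposition \ref{final} and (L2). \qed

\end{document}
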